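\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\P{\mathbb P}\def\BB{\mathbf B}
\def\d{{\rm d}}\def\e{{\rm e}}\def\tr{{\rm tr}\,}
\def\<{\langle}\def\>{\rangle}

\title{\bf Co-Adapted Couplings of Hypoelliptic Diffusions: Existence in Step Two and Failure in Step Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By treating the difference of two solutions as a control system, successful co-adapted couplings are constructed for all step-two H\"ormander diffusions on compact manifolds. They are shown not to exist, even after a change of measure, for a Brownian motion of dimension at least four together with its iterated integrals up to order three. This disproves a conjecture of Kendall.
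\end{abstract}

\section{Introduction}

Coupling by change of measure, introduced in \cite{ATW}, was extended to degenerate stochastic differential equations in \cite{GW}, and to degenerate equations with delay by Bao, Wang and Yuan \cite{BWY}. The idea of \cite{BWY} is to read the difference of two solutions as a control system. A control is inserted in the noisy components, a rank condition transmits it to the other components, and the difference is driven to zero at a prescribed time. We study a related question going back to Ben Arous, Cranston and Kendall \cite{BCK}: which hypoelliptic diffusions have a successful co-adapted coupling?

Such couplings were found for the Heisenberg and Kolmogorov diffusions in \cite{BCK}, for iterated time integrals in \cite{KP}, for a Brownian motion with all its L\'evy areas in \cite{K}, and on $SU(2)$ in \cite{Be}. Polynomial integrals of a planar Brownian motion are treated in \cite{BK}. Kendall \cite{K} conjectured that the L\'evy areas can be replaced by any finite set of iterated path and time integrals, provided the initial values are algebraically compatible. The negative results known to us say only that co-adapted couplings may be slow \cite{BGM}, or may fail to keep the two processes at bounded distance \cite{BJ}. The aim of this paper is to show that step two is always enough on compact manifolds, and that the conjecture is false in step three.

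Consider the Stratonovich equation
\begin{equation}\label{E}
\d X(t)=\sum_{i=1}^mV_i(X(t))\circ\d B^i(t)+V_0(X(t))\d t,
\end{equation}
and let $X,X'$ be solutions driven by $B,B'$. The pair is a \emph{co-adapted coupling} if $B$ and $B'$ are Brownian motions for one and the same filtration. More generally, we call it a \emph{coupling by change of measure} if this holds for $B$ and $B'-\int_0^\cdot h(t)\d t$, where $h$ is progressively measurable and $\int_0^t|h(s)|^2\d s<\infty$ a.s.\ for all $t$. The couplings in \cite{GW,BWY} have the form $B'=B+\int_0^\cdot h(t)\d t$. A coupling is \emph{successful} if
$$\tau:=\inf\{t\ge0:X(t)=X'(t)\}$$
is a.s.\ finite. We first work on $\R^d$ with the following assumption, where $O\subset\R^d$ is open.

\paragraph{(A)} \emph{The fields $V_0,\dots,V_m$ are smooth and bounded together with all their derivatives, and for some $\kappa>0$,}
$$\sum_{i=1}^m\<V_i(z),e\>^2+\sum_{1\le i<j\le m}\<[V_i,V_j](z),e\>^2\ge\kappa|e|^2,\qquad z\in O,\ e\in\R^d.$$

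Compared with \cite{BCK,K,Be}, no group structure is assumed, the rank of $V_1,\dots,V_m$ may vary, and the drift is arbitrary.

\begin{thm}\label{T1}
Assume {\bf(A)} and let $\gamma\in(0,1)$. There exists a constant $C>0$ such that for any $T\in(0,1]$, $\xi\in O$ and $\xi'\in\R^d$, some co-adapted coupling starting at $(\xi,\xi')$ satisfies
$$\P\big(X(T)\ne X'(T),\ X(t)\in O\text{ for all }t\le T\big)\le C\Big(\frac{|\xi-\xi'|}T\Big)^\gamma.$$
\end{thm}

\begin{cor}\label{C1}
Let $V_0,\dots,V_m$ be smooth vector fields on a compact connected manifold $M$, such that $V_i$ and $[V_i,V_j]$, $1\le i,j\le m$, span every tangent space. Then there exist constants $C,c>0$ such that from any two starting points there is a co-adapted coupling with $\P(\tau>t)\le C\e^{-ct}$ for all $t\ge0$.
\end{cor}

Next, let $\BB=(\BB^{i_1\cdots i_k})_{1\le k\le\ell}$ be the iterated integrals of an $m$-dimensional Brownian motion up to order $\ell$:
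$$\BB^i=B^i,\qquad \d\BB^{i_1\cdots i_k}=\BB^{i_1\cdots i_{k-1}}\circ\d B^{i_k}.$$
The algebraically compatible values are those obeying the shuffle relations, the first of which is $\BB^{ij}+\BB^{ji}=\BB^i\BB^j$. They form the free nilpotent group $G_{m,\ell}$. On this group $\BB$ solves (\ref{E}) with left invariant fields satisfying H\"ormander's condition and with $V_0=0$.

\begin{thm}\label{T2}
Let $m\ge4$ and $\ell\ge3$. For any two distinct starting points in $G_{m,\ell}$ and any coupling by change of measure, in particular any co-adapted coupling, we have $\P(\tau<\infty)=0$.
\end{thm}

\begin{cor}\label{C2}
There is a compact connected manifold with four vector fields, whose brackets of length at most three span every tangent space, such that no co-adapted coupling of $(\ref{E})$ with $V_0=0$ from distinct points meets with positive probability.
\end{cor}

So the number two in Corollary \ref{C1} cannot be raised. The obstruction is not a lack of regularity: the estimate $|\nabla P_tf|\le CP_t|\nabla f|$ has recently been proved on all Lie groups of polynomial growth \cite{LY}, hence on $G_{m,\ell}$. Our proof of Theorem \ref{T2} needs four Brownian motions, and we do not decide the case $m=3$.

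Both theorems come from an equation for the difference $\Theta$ of the two solutions. For Theorem \ref{T1} we steer $\Theta$ to zero in the spirit of \cite{BWY}, using a feedback with singular gain as in \cite{W}. Since no drift may be added, the control acts through the correlation of $B$ and $B'$. The use of rotations to move areas, and of reflection to contract positions, is due to Kendall \cite{K}. For Theorem \ref{T2} we derive a closed equation for $\Theta$, in which every coupling appears as a control, and show that no control reaches zero. For this we combine the classical Lyapunov test for polarity with an implicitly defined homogeneous norm of the type used in \cite{HS}.

Theorem \ref{T1} and Corollary \ref{C1} are proved in Section 2, and Theorem \ref{T2} in Section 3. Section 4 contains examples, one of which proves Corollary \ref{C2}.

\section{Proofs of Theorem \ref{T1} and Corollary \ref{C1}}

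Let $V=(V_1,\dots,V_m)$, let $L$ be the generator, and write (\ref{E}) in It\^o form as $\d X=V(X)\d B+\tilde V(X)\d t$. In this section $C$ denotes constants depending only on the vector fields, $\kappa$ and $\gamma$.

By {\bf(A)}, for $z\in O$ there are linear maps $u_z:\R^d\to\R^m$ and $\Lambda_z:\R^d\to\mathfrak{so}(m)$, bounded and Lipschitz in $z$, such that
\begin{equation}\label{RI}
V(z)u_z(e)+\sum_{i<j}\Lambda_z(e)_{ij}[V_i,V_j](z)=e,\qquad e\in\R^d.
\end{equation}
Indeed, if $H_z$ is the matrix with columns $V_i(z)$ and $[V_i,V_j](z)$, take the right inverse $H_z^*(H_zH_z^*)^{-1}$. We extend $u$ and $\Lambda$ to bounded Lipschitz functions of $z\in\R^d$.

Fix $\theta>0$ such that $c:=(2-\gamma)(1-2\theta)-1>0$. Let $\chi:[0,1]\to[0,1]$ be smooth, equal to $1$ on $[0,\theta]$ and to $0$ on $[2\theta,1]$. Let $\tilde B$ be a real Brownian motion independent of $B$. For constants $k,K\ge1$ to be chosen, let $X'$ be driven by
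\begin{equation}\label{CP}
\d B'=J\d B+\e^Av\,\d\tilde B,\qquad J:=\e^A(I-vv^*)^{1/2}.
\end{equation}
The controls $A\in\mathfrak{so}(m)$ and $v\in\R^m$ are given in feedback form by
\begin{equation}\label{FB}
\begin{split}
&\d x=\d B'-\d B+k\,u_X(\beta)\d t,\quad x(0)=0,\qquad w:=X'-X-V(X)x,\\
&\Theta=(\alpha,\beta):=\Big(\frac x{\sqrt{T-t}},\frac w{T-t}\Big),\qquad r:=|\Theta|,\\
&A:=-k\Lambda_X(\beta),\qquad v:=\sqrt K\,\chi\big(|\beta|^2/r^2\big)\alpha.
\end{split}
\end{equation}
Here $x$ is an auxiliary process, so its drift does not affect $B'$. We use this feedback up to
$$\sigma:=T\wedge\inf\{t\in[0,T):r(t)\notin(0,\delta)\text{ or }X(t)\notin O\},$$
and set $A=0$, $v=0$ afterwards. The constant $\delta\in(0,1)$ is taken so small that $|A|\le1$ and $|v|\le\frac12$ whenever $r\le\delta$. The system for $(X,X',x)$ has locally Lipschitz coefficients before $\sigma$, so it is well defined. Since $JJ^*+\e^Avv^*\e^{-A}=I$, the process $B'$ is a Brownian motion, and the coupling is co-adapted. Note that
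\begin{equation}\label{DX}
|X'-X|+|x|\le Cr\sqrt{T-t},\qquad |J-I-A|\le C(|A|^2+|v|^2).
\end{equation}

\begin{lem}\label{L21}
For $t<\sigma$ we have
\begin{align*}
\d\alpha&=\frac{b_1}{T-t}\d t+\frac{(J-I)\d B+\e^Av\,\d\tilde B}{\sqrt{T-t}},\\
\d\beta&=\frac{b_2-(k-1)\beta}{T-t}\d t+\frac{N_1\d B'+N_2\d B}{\sqrt{T-t}},
\end{align*}
where $|b_1|\le Ckr$, $|b_2|\le C(r+|A|^2+|v|^2)$ and $|N_1|+|N_2|\le Cr$.
\end{lem}

\begin{proof}
The first equation holds with $b_1=\frac12\alpha+k\sqrt{T-t}\,u_X(\beta)$. Since $\d\<x^i,B^j\>=(J-I)_{ij}\d t$, It\^o's formula gives
\begin{align*}
\d w={}&\{V(X')-V(X)\}\d B'-\sum_j(\nabla_{V_j}V)(X)x\,\d B^j\\
&+\{\tilde V(X')-\tilde V(X)-(LV)(X)x\}\d t\\
&-\Big\{kV(X)u_X(\beta)+\sum_{i,j}(J-I)_{ij}(\nabla_{V_j}V_i)(X)\Big\}\d t.
\end{align*}
As $A$ is antisymmetric, $\sum_{i,j}A_{ij}\nabla_{V_j}V_i=-\sum_{i<j}A_{ij}[V_i,V_j]$. So, by (\ref{RI}) and (\ref{DX}), the last bracket equals $k\beta$ up to an error of at most $C(|A|^2+|v|^2)$. By (\ref{DX}), all other coefficients are bounded by $Cr\sqrt{T-t}$. It remains to use $\d\beta=(\d w+\beta\,\d t)/(T-t)$.
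\end{proof}

The component $\beta$ is damped at rate $k-1$. To damp $\alpha$, a coupling by change of measure would give $B'$ a drift proportional to $-x/(T-t)$. The radial noise $v\,\d\tilde B$ takes the place of this drift, because it acts on concave functions of $|\alpha|$ in the same way. The next lemma makes this precise.

\begin{lem}\label{L22}
Let $F_\eta(\Theta):=(|\beta|^2+\eta^2|\alpha|^2)^{\gamma/2}$ and $F:=F_\eta+k^{-2}F_1$, where $\eta^\gamma=c/(4k^2)$. There exist $k,K,\delta$, independent of $T,\xi,\xi'$, such that $F(\Theta(t\wedge\sigma))$, $t<T$, is a supermartingale.
\end{lem}

\begin{proof}
We may assume $0<r(0)<\delta$. Let $D$ be $T-t$ times the drift of $F(\Theta)$, and let $C'$ denote constants which may also depend on $k$ and $K$. After multiplication by $T-t$, the covariance of $\alpha$ is $vv^*+AA^*$, and the mixed covariance of $\alpha$ and $\beta$ is bounded by $Ckr^2$, both up to errors of at most $C'r^3$. Since $F$ is homogeneous of degree $\gamma$ and smooth away from $0$, Lemma \ref{L21} yields
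\begin{align*}
D\le{}&-(k-1)\<\beta,\nabla_\beta F\>+\frac K2\chi^2\,\nabla_\alpha^2F(\alpha,\alpha)\\
&+C\sum_{1\le i+j\le2}k^ir^{i+j}|\nabla_\alpha^i\nabla_\beta^jF|+C'r^{1+\gamma}.
\end{align*}
Put $R:=(|\beta|^2+\eta^2|\alpha|^2)^{1/2}\in[\eta r,r]$. We have $|\nabla_\alpha^i\nabla_\beta^jF_\eta|\le C\eta^iR^{\gamma-i-j}$ and $k\eta\le1$. Hence the sum above is at most $Cr^2R^{\gamma-2}+Cr^\gamma\le Cr^2R^{\gamma-2}$. Also, $\<\beta,\nabla_\beta F\>\ge\gamma|\beta|^2R^{\gamma-2}$.

Where $\chi\ne0$ we have $|\alpha|^2\ge(1-2\theta)r^2\ge r^2/2$, so that
$$\nabla_\alpha^2F_1(\alpha,\alpha)=\gamma|\alpha|^2r^{\gamma-2}\Big(1-(2-\gamma)\frac{|\alpha|^2}{r^2}\Big)\le-\frac{\gamma c}2r^\gamma.$$
Moreover, $\nabla_\alpha^2F_\eta(\alpha,\alpha)\le\gamma\eta^2|\alpha|^2R^{\gamma-2}\le\gamma\eta^\gamma r^\gamma$. Altogether,
$$D\le\{Cr^2-(k-1)\gamma|\beta|^2\}R^{\gamma-2}-\frac{K\gamma c}{8k^2}\chi^2r^\gamma+C'r^{1+\gamma}.$$
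First choose $k$ with $(k-1)\gamma\theta\ge C+1$. Then the first term is at most $-r^\gamma$ when $|\beta|^2\ge\theta r^2$. Next choose $K$ with $K\gamma c/(8k^2)\ge C\eta^{\gamma-2}+1$. When $|\beta|^2<\theta r^2$ we have $\chi=1$, and the first two terms add up to at most $-r^\gamma$. Finally choose $\delta\le1/C'$. Then $D\le0$ before $\sigma$. Since $F(\Theta(\cdot\wedge\sigma))$ is bounded and continuous, the assertion follows by localization away from $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We have $r(0)=|\xi-\xi'|/T$ and $k^{-2}r^\gamma\le F\le2r^\gamma$. By Lemma \ref{L22},
$$\P\big(\sigma<T,\ r(\sigma)\ge\delta\big)\le2k^2\delta^{-\gamma}\Big(\frac{|\xi-\xi'|}T\Big)^\gamma.$$
Suppose that this event does not occur and that $X$ stays in $O$ up to time $T$. If $\sigma<T$, then $r(\sigma)=0$, so the solutions meet at $\sigma$ and stay together. If $\sigma=T$, then $|X'(t)-X(t)|\le C\delta\sqrt{T-t}\to0$ as $t\uparrow T$ by (\ref{DX}). In both cases $X(T)=X'(T)$.
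\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Cover $M$ by finitely many images of the unit ball under charts defined on the ball of radius $3$. In each chart let $O$ be the ball of radius $2$, and cut the fields off outside $O$, so that {\bf(A)} holds. Choose $T\in(0,1]$ so small that a solution starting in the ball of radius $3/2$ leaves $O$ before time $T$ with probability at most $1/8$. Use the pair $(B,B')$ given by Theorem \ref{T1} to drive the equation on $M$. Then, for a fixed Riemannian distance, there is $\varepsilon>0$ such that solutions starting at distance less than $\varepsilon$ coincide at time $T$ with probability at least $1/2$.

Let $U$ be a ball of radius $\varepsilon/2$. By Chow's theorem and the Stroock--Varadhan support theorem, $\P(X(1)\in U)>0$ for every starting point. This probability is lower semicontinuous in the starting point, hence bounded below by some $p_0>0$. Now run the two solutions independently for one unit of time. If both are then in $U$, use the above coupling for time $T$, and otherwise continue independently for time $T$. Repeat this until they coincide. Given the past, each round succeeds with probability at least $p_0^2/2$.
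\end{proof}

\section{Proof of Theorem \ref{T2}}

Until the final proof we take $m=4$. Let $(e_i)$ be the standard basis of $\R^4$, and give $\Lambda^2\R^4$ the orthonormal basis $(e_i\wedge e_j)_{i<j}$. The processes
$$Y:=\sum_{i,j}\BB^{ij}e_i\wedge e_j,\qquad Z:=\sum_{i,j,k}(\BB^{ijk}+\BB^{jik})\,e_i\otimes(e_j\wedge e_k)$$
satisfy
$$\d Y=B\wedge\circ\d B,\qquad\d Z=B\otimes(B\wedge\circ\d B).$$

We shall use only a part of $Z$. On $\R^4\otimes\Lambda^2\R^4$ consider the maps $b\otimes\omega\mapsto b\wedge\omega$ and $b\otimes\omega\mapsto\iota_b\omega$, where $\iota$ is the interior product. Inspection of the basis shows that each of them, composed with its adjoint, is three times the identity of its target space, and that the two adjoints have orthogonal ranges. Let $\Pi$ be the orthogonal projection onto the intersection of the two kernels. Since $|b\wedge\omega|^2+|\iota_b\omega|^2=|b|^2|\omega|^2$, we obtain $|\Pi(b\otimes\omega)|^2=\frac23|b|^2|\omega|^2$. Put
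$$P:=\tfrac{\sqrt3}2\Pi,\qquad[a,b,c]:=P\big(a\otimes(b\wedge c)\big).$$
As $\Pi$ vanishes on the ranges of the two adjoints, we have
\begin{equation}\label{PI}
\begin{split}
&|P(b\otimes\omega)|^2=\tfrac12|b|^2|\omega|^2,\qquad\sum_i[e_i,a,e_i]=0,\\
&[a,b,c]+[b,c,a]+[c,a,b]=0.
\end{split}
\end{equation}

Fix a coupling by change of measure. Let $U:=\frac12(B'+B)$, and define the difference $\Theta=(x,y,z)$ by
\begin{equation}\label{TH}
\begin{split}
&x:=\tfrac12(B'-B),\qquad y:=\tfrac14(Y'-Y)-\tfrac12U\wedge x,\\
&z:=P(U\otimes y)-\tfrac16P(Z'-Z)+\tfrac13[U,U,x].
\end{split}
\end{equation}
Then $\Theta=0$ whenever $\BB=\BB'$.

By the Kunita--Watanabe inequality, $\d\<B'^i,B^j\>=J_{ij}\d t$ for a matrix $J$ of operator norm at most $1$. So the covariance rate of $(x,U)$ is
$$\Sigma=\begin{pmatrix}S&A\\-A&I-S\end{pmatrix},\qquad S:=\frac I2-\frac{J+J^*}4,\quad A:=\frac{J-J^*}4.$$
We have $0\le\Sigma\le I$, because the rate of $\<a,x\>+\<b,U\>$ is at most $\frac14(|a+b|+|a-b|)^2\le|a|^2+|b|^2$. Let $\|\cdot\|$ be the Hilbert--Schmidt norm, $n:=\tr S\in[0,4]$ and $S^\circ:=S-\frac n4I$. From $\|S-\frac12I\|^2+\|A\|^2=\frac14\|J\|^2\le1$ we get
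\begin{equation}\label{SA}
\|S^\circ\|^2+\|A\|^2\le n-\frac{n^2}4.
\end{equation}

\begin{lem}\label{L31}
The difference solves the It\^o equation $\d\Theta=\Gamma_\Theta(\d x,\d U)+b_\Theta\,\d t$, where
\begin{align*}
\Gamma_\Theta(v,u)&:=\Big(v,\ x\wedge u,\ P(u\otimes y)-\tfrac13[x,x,v]\Big),\\
b_\Theta&:=\Big(0,\ \tfrac12\sum_{i,j}A_{ij}e_i\wedge e_j,\ -\tfrac23\sum_{i,j}S^\circ_{ij}[e_i,x,e_j]\Big).
\end{align*}
\end{lem}

\begin{proof}
We first compute with Stratonovich differentials. Substituting $B'=U+x$ and $B=U-x$ gives $\d(Y'-Y)=2U\wedge\circ\d x+2x\wedge\circ\d U$. Hence $\d y=x\wedge\circ\d U$. Similarly,
\begin{align*}
\tfrac12\d P(Z'-Z)&=[x,U,\circ\d U]+[U,x,\circ\d U]+[U,U,\circ\d x]+[x,x,\circ\d x],\\
\d[U,U,x]&=[\circ\d U,U,x]+[U,\circ\d U,x]+[U,U,\circ\d x].
\end{align*}
The cyclic identity in (\ref{PI}) gives $[x,U,u]-[u,U,x]=[U,x,u]$. So the first line minus the second equals $3[U,x,\circ\d U]+[x,x,\circ\d x]$. Since $[U,x,\circ\d U]=P(U\otimes\circ\d y)$, it follows that
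$$\d z=P(\circ\d U\otimes y)-\tfrac13[x,x,\circ\d x].$$
The It\^o correction for $y$ is $\frac12\sum A_{ij}e_i\wedge e_j$. As $S$ is symmetric, the correction for $z$ is
$$\tfrac12\sum_{i,j}(I-S)_{ij}[e_i,x,e_j]-\tfrac16\sum_{i,j}S_{ij}[e_i,x,e_j].$$
By the second identity in (\ref{PI}), multiples of $I$ do not contribute to these sums. This gives $b_\Theta$.
\end{proof}

For $\Theta\ne0$ let $N=N(\Theta)>0$ be the unique solution of
$$\frac{|x|^2}{N^2}+\frac{|y|^2}{N^4}+\frac{|z|^2}{N^6}=1,$$
and put $N(0)=0$. Then $N$ is continuous, smooth away from $0$, and
$$N(\lambda x,\lambda^2y,\lambda^3z)=\lambda N(x,y,z),\qquad\lambda>0.$$
Let $\rho:=\log N$. In the next two lemmas we assume $N(\Theta)=1$ and write
$$p:=|x|^2,\quad q:=|y|^2,\quad s:=|z|^2,\quad\text{so that }p+q+s=1,$$
$$\tilde\Theta:=(x,2y,3z),\qquad w:=p+2q+3s\in[1,3],\qquad W:=|\tilde\Theta|^2=p+4q+9s.$$

\begin{lem}\label{L32}
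For any vector $\zeta$ we have
$$w\nabla_\zeta\rho=\<\Theta,\zeta\>,\qquad w\nabla^2\rho(\zeta,\zeta)\ge|\zeta|^2-\frac2W\<\tilde\Theta,\zeta\>^2.$$
\end{lem}

\begin{proof}
Differentiate $\e^{-2\rho}|x|^2+\e^{-4\rho}|y|^2+\e^{-6\rho}|z|^2=1$ along $\zeta$. The first derivative gives the first formula. With $a:=\nabla_\zeta\rho$, the second derivative gives
$$w\nabla^2\rho(\zeta,\zeta)=|\zeta|^2-4a\<\tilde\Theta,\zeta\>+2Wa^2.$$
Minimizing the right-hand side over $a\in\R$ finishes the proof.
\end{proof}

The following estimate is the key point. It holds for every value of the control $J$.

\begin{lem}\label{L33}
Let $Q:=\Gamma_\Theta\Sigma\Gamma_\Theta^*$. Then
$$\Phi:=\tr Q-\frac2W\<Q\tilde\Theta,\tilde\Theta\>+2\<\Theta,b_\Theta\>\ge\frac{p+q}{40}.$$
\end{lem}

\begin{proof}
Write $Tu:=P(u\otimes y)$ and $Rv:=[x,x,v]$. By (\ref{PI}),
$$|Tu|^2=\tfrac q2|u|^2,\qquad|Rv|^2=\tfrac p2|x\wedge v|^2,\qquad\|R\|^2=\tfrac32p^2,\qquad Rx=0.$$
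Put $k:=1-p-\frac q2=\frac q2+s$. We estimate the three terms of $\Phi$ in turn.

(a) The component $x$ contributes $n$ to $\tr Q$. The component $y$ contributes
$$p\,\tr(I-S)-\<(I-S)x,x\>\ge p(3-n).$$
The component $z$ contributes at least
$$\frac q2(4-n)-\frac23\|A\|\,\|R^*T\|\ge\frac q2(4-n)-\frac{p\sqrt q}{\sqrt3}\|A\|.$$
Therefore,
$$\tr Q\ge3p+2q+kn-\frac{p\sqrt q}{\sqrt3}\|A\|.$$

(b) We have
$$\<\tilde\Theta,\Gamma_\Theta(v,u)\>=\<x-R^*z,v\>+2\<y,x\wedge u\>+3\<z,Tu\>.$$
Since $R^*z$ is orthogonal to $x$, the coefficient of $v$ has squared norm at most $p+\frac12p^2s$. The coefficient of $u$ has squared norm at most
$$\Big(2\sqrt{pq}+3\sqrt{qs/2}\Big)^2\le(4q+9s)\Big(p+\frac q2\Big)=(W-p)(1-k).$$
As $\Sigma\le I$, it follows that
$$\frac2W\<Q\tilde\Theta,\tilde\Theta\>\le2(1-k)+\frac{p(q+2s+ps)}W\le2p+q+\frac p4.$$
In the last step we used $4(q+2s+ps)\le W$, which follows from $4ps\le(p+s)^2\le p+s$.

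(c) The second component of $b_\Theta$ has norm $\|A\|/\sqrt2$. The third has norm at most $\frac23\cdot\frac{\sqrt3}2\sqrt p\,\|S^\circ\|$. Hence
$$2\<\Theta,b_\Theta\>\ge-\sqrt{2q}\,\|A\|-\frac2{\sqrt3}\sqrt{ps}\,\|S^\circ\|.$$

Now put
$$E:=\tfrac34p+q,\qquad M^2:=(2+2p)q+\tfrac43ps,\quad M\ge0.$$
Since $(\sqrt2+p/\sqrt3)^2\le2+2p$, estimates (a)--(c), the Cauchy--Schwarz inequality and (\ref{SA}) give
$$\Phi\ge E+kn-M\sqrt{n-n^2/4}\ge E+2k-\sqrt{4k^2+M^2}.$$
For the last inequality, write $n=2+2\cos\varphi$, so that $\sqrt{n-n^2/4}=|\sin\varphi|$.

Using $p+q+s=1$, we have $M^2=4pq+2q^2+2qs+\frac43ps$. Thus
\begin{align*}
(E+2k)^2-(4k^2+M^2)&=\big(\tfrac34p+q\big)\big(\tfrac34p+3q+4s\big)-M^2\\
&=\tfrac9{16}p^2-pq+q^2+\tfrac53ps+2qs\\
&\ge\tfrac1{10}(p+q)^2+\tfrac1{10}(p+q)s=\tfrac1{10}(p+q).
\end{align*}
Here we used that the form $\frac{37}{80}p^2-\frac65pq+\frac9{10}q^2$ is positive definite. Consequently $\sqrt{4k^2+M^2}\le E+2k\le2$, and $\Phi\ge\frac14\cdot\frac1{10}(p+q)$.
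\end{proof}

\begin{prp}\label{P34}
Let $\theta:=1/960$, and let $\sigma$ be a stopping time. On $\{\sigma<\infty,\ \Theta(\sigma)\ne0\}$ we have, for all $\varepsilon\in(0,1)$,
$$\P\bigg(\inf_{t\ge\sigma}N(\Theta(t))\exp\Big[480\int_\sigma^t|h(a)|^2\d a\Big]<\varepsilon N(\Theta(\sigma))\ \bigg|\ \mathcal F_\sigma\bigg)\le\varepsilon^\theta.$$
In particular, on this event $\Theta$ a.s.\ never vanishes after $\sigma$.
\end{prp}

\begin{proof}
We work between $\sigma$ and the next zero of $\Theta$. Let $\hat\Theta:=(x/N,y/N^2,z/N^3)$, let $p,q,s,w,\Phi$ refer to $\hat\Theta$, and put $g:=\sqrt{p+q}/N$. The dilation which takes $\Theta$ to $\hat\Theta$ takes $\Gamma_\Theta$ to $N^{-1}\Gamma_{\hat\Theta}$ and $b_\Theta$ to $N^{-2}b_{\hat\Theta}$, and it changes $\rho$ by a constant. Moreover,
\begin{align*}
|\<\hat\Theta,\Gamma_{\hat\Theta}(v,u)\>|&\le\Big(\sqrt p+\frac{p\sqrt s}{3\sqrt2}\Big)|v|+\Big(\sqrt{pq}+\sqrt{qs/2}\Big)|u|\\
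&\le2\sqrt{p+q}\,|(v,u)|.
\end{align*}
Both $x$ and $U$ have drift $h/2$. By It\^o's formula and Lemmas \ref{L31}--\ref{L33}, the martingale part $\mathcal M$ of $\rho(\Theta)$ satisfies $\d\<\mathcal M\>\le4g^2\d t$, and the drift of $\rho(\Theta)$ is at least
$$\frac\Phi{2wN^2}-2g|h|\ge\frac{g^2}{240}-2g|h|\ge\frac{g^2}{480}-480|h|^2.$$
Hence $\d\rho(\Theta)+480|h|^2\d t\ge\d\mathcal M+\frac\theta2\d\<\mathcal M\>$. With $\mathcal M(\sigma)=0$, this means that
$$\bigg(\frac{N(\Theta(t))}{N(\Theta(\sigma))}\exp\Big[480\int_\sigma^t|h(a)|^2\d a\Big]\bigg)^{-\theta}\le\exp\Big[-\theta\mathcal M(t)-\frac{\theta^2}2\<\mathcal M\>(t)\Big].$$
The right-hand side is a positive local martingale starting at $1$, so it exceeds $\varepsilon^{-\theta}$ with conditional probability at most $\varepsilon^\theta$. If $\Theta$ reached zero in finite time, the left-hand side would tend to infinity. So this has probability zero, and both assertions follow.
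\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $m\ge4$ and $\ell\ge3$, and let $g\ne g'$ be the starting points. For each set of four indices, the corresponding coordinates of $B$ and $B'$ form a coupling by change of measure, and define a process $\Theta$ by (\ref{TH}). Apply Proposition \ref{P34} with $\sigma=\inf\{t\ge0:N(\Theta(t))\ge1/j\}$ for all $j\ge1$. It follows that a.s., if one of these processes vanishes at a time $t$, then it vanishes on $[0,t]$.

On $\{\tau<\infty\}$ all of them vanish at $\tau$. Therefore $B=B'$ on $[0,\tau]$. Since the equation is left invariant, $g^{-1}\BB=g'^{-1}\BB'$ on $[0,\tau]$. As $\BB(\tau)=\BB'(\tau)$, this gives $g=g'$, a contradiction. Hence $\P(\tau<\infty)=0$.
\end{proof}

\section{Examples}

The first example illustrates Corollary \ref{C1}, and the second proves Corollary \ref{C2}. The third shows that the correlation control in (\ref{CP}) cannot be replaced by a drift alone.

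\begin{exa}
A contact distribution, together with its first brackets, spans the tangent bundle. So Corollary \ref{C1} applies to the sub-Riemannian Brownian motion on any compact connected contact manifold, with any smooth drift. It also applies to $V_1=\partial_1$ and $V_2=(\sin x_1)\partial_2$ on the two-dimensional torus, where the rank of the noise is not constant.
\end{exa}

\begin{exa}
The Lie algebra of $G_{4,3}$ has rational structure constants, so $G_{4,3}$ contains a cocompact lattice $\mathcal L$. The four left invariant fields descend to the compact connected manifold $M=\mathcal L\backslash G_{4,3}$, where their brackets of length at most three span every tangent space. Given a co-adapted coupling on $M$ from distinct points, lift it to $(\BB,\BB')$ starting at $(g,g')$. Then $\lambda g\ne g'$ for all $\lambda\in\mathcal L$. The processes on $M$ meet only if $\lambda\BB(t)=\BB'(t)$ for some $t$ and some $\lambda\in\mathcal L$. For each $\lambda$ this has probability zero, by Theorem \ref{T2} applied to $(\lambda\BB,\BB')$. Since $\mathcal L$ is countable, Corollary \ref{C2} follows.
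\end{exa}

\begin{exa}
Let $m\ge3$ and $\ell=2$, and consider only couplings with $\d B'=\d B+h\,\d t$, as in \cite{GW,BWY}. We show that they never meet from distinct points, although a successful co-adapted coupling exists by \cite{K}.

By stopping, we may assume that $\int_0^\infty|h|^2\d t$ is bounded. By Girsanov's theorem, $U$ is then a Brownian motion under an equivalent probability. With $x,y$ as in (\ref{TH}), we have $\d x=\frac12h\,\d t$ and $\d y=x\wedge\d U$. Let $H:=|y|^2+|x|^4$, which vanishes exactly when the two processes coincide. Under the new probability, the drift of $\log H$ is
$$\frac{(m-1)|x|^2}H-\frac{2|\iota_xy|^2}{H^2}+\frac{2|x|^2\<x,h\>}H\ge\frac{2|x|^6}{H^2}-\frac{2|x|^3|h|}H\ge-\frac{|h|^2}2.$$
So, until $H$ vanishes, $\log H$ is bounded below by a continuous local martingale minus a constant. A continuous local martingale cannot converge to $-\infty$. Hence $H$ never vanishes.
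\end{exa}

\end{document}
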